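\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{The SHAI property for $L^1$ and its failure\\
for complemented subspaces of $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Johnson, Phillips and Schechtman proved that a Banach space has the SHAI
(surjective homomorphisms are injective) property if it has an
unconditional finite dimensional decomposition with their property (\#)
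and a disjoint lower estimate. We remove the lower estimate. We also
prove that $L^1(0,1)$, all separable $C(K)$ spaces, and the space of
compact operators on $\ell^2$ have the SHAI property. In the other
direction, for $1<p<\infty$, $p\ne2$, we construct a complemented subspace
$X$ of $L^p(0,1)$ with an unconditional basis such that both $X$ and
$\ell^p(X)$ fail the SHAI property. The space $X$ is not isomorphic to its
square, and it has continuum many mutually non isomorphic complemented
subspaces.
\end{abstract}

\section{The main results}

Write $L(X)$ for the algebra of bounded operators on a real or complex
Banach space $X$. In the terminology of Horv\'ath \cite{Horv}, $X$ has the
\emph{SHAI property} if every continuous algebra homomorphism from $L(X)$
onto $L(Y)$, with $Y$ a non zero Banach space, is injective. (Continuity
is automatic; see \cite[Theorem 5.1.5]{Dales}.) The classical sequence
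spaces have this property \cite{Horv}, \cite{HK}. Johnson, Phillips and
Schechtman \cite[Theorem 1.4]{JPS} proved it for every space with an
unconditional finite dimensional decomposition (FDD) that satisfies two
conditions: a self-similarity condition (\#), recalled below, and a
disjoint lower $p$ estimate for some $p<\infty$. Their theorem covers
$L^p=L^p(0,1)$ for $1<p<\infty$. Recently Konstantos \cite{Kon} observed
that (\#) can be weakened to a condition (\#$'$), the lower estimate being
retained, and used this to prove the SHAI property for the complemented
subspaces of $L^p$ built by Bourgain, Rosenthal and Schechtman \cite{BRS}.

Theorem \ref{thm:main} shows that no lower estimate is needed. We then
answer the questions from \cite{JPS} that remained open. The space
$C_\infty$ of compact operators on $\ell^2$ has the SHAI property
(Corollary \ref{cor:compact}), and so does $L^1$
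(Theorem \ref{thm:L1}; this is \cite[Problem 1.9]{JPS}). The method also
handles all separable $C(K)$ spaces (Theorem \ref{thm:CK}). On the other
hand, for $1<p<\infty$, $p\ne2$, a complemented subspace of $L^p$ can fail
the SHAI property, even if it has an unconditional basis and is isomorphic
to its square (Theorem \ref{thm:example}). This settles the two parts of
\cite[Problem 2.7]{JPS} left open in \cite{Kon}. The construction also
answers \cite[Problem 1.8]{JPS} on minimal idempotents, and the question,
recalled in \cite[Remark 1.7]{JPS}, whether each infinite dimensional
complemented subspace of $L^p$ is isomorphic to its square. Numbered
references to \cite{JPS} follow its arXiv version of February 2021.

Throughout this section $X$ is separable, $Y\ne\{0\}$, and
$\Phi\colon L(X)\to L(Y)$ is a continuous surjective homomorphism. Then
$\Phi(I)=I$, and the cardinality of $L(Y)$ is at most the continuum $\cc$.
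By the open mapping theorem there is $\kappa$ such that each $S\in L(Y)$
has a preimage of norm at most $\kappa\|S\|$. If $\Phi$ is not injective,
its kernel is a non zero ideal, so $\Phi$ vanishes on the operators of
finite rank.

By a \emph{system of projections} on $X$ we mean a bounded family
$(P_A)_{A\subset\N}$ in $L(X)$ such that $P_AP_B=P_{A\cap B}$ for all
$A,B$, and $P_{A\cup B}=P_A+P_B$ for disjoint $A,B$. We put
$P_n=P_{\{n\}}$. The basis projections of an unconditional FDD form such a
system. An \emph{almost disjoint continuum} is a family
$(N_\alpha)_{\alpha<\cc}$ of infinite subsets of $\N$ with pairwise finite
intersections. The idea of using such a family to produce $2^\cc$
operators on $Y$ is from \cite{JPS}, where the lower estimate makes the
relevant sums converge. Our starting point is that the bound on the
cardinality of $L(Y)$ already forces convergence.

\begin{proposition}\label{prop:count}
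Let $(P_A)$ be a system of projections on $X$ and let
$(N_\alpha)_{\alpha<\cc}$ be an almost disjoint continuum. Then there is
$\alpha$ such that
\[
\Phi(P_{N_\alpha})y=\sum_{n\in N_\alpha}\Phi(P_n)y
\qquad\text{for all }y\in Y .
\]
\end{proposition}

\begin{proof}
Put $\pi(A)=\Phi(P_A)$. Counting rank one operators gives $|Y^*|\le\cc$.
Since $|(\ell^\infty)^*|=2^\cc$, the Hahn--Banach theorem shows that $Y$
contains no copy of $\ell^\infty$. The Diestel--Faires theorem
\cite[Theorem I.4.2]{DU} says that a bounded finitely additive measure on
a $\sigma$-algebra with values in such a space is strongly additive. Thus
$\sum_k\pi(A_k)y$ converges whenever $y\in Y$ and the sets $A_k$ are
disjoint.

Let $\cJ$ be an ideal of subsets of $\N$, directed by inclusion. For each
$y$ the net $(\pi(A)y)_{A\in\cJ}$ is Cauchy, since otherwise there would
be an increasing sequence $(A_k)$ with
$\inf_k\|\pi(A_{k+1}\setminus A_k)y\|>0$. So $(\pi(A))_{A\in\cJ}$ has a
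strong limit $\pi(\cJ)\in L(Y)$.

For $\Gamma\subset\cc$, let $\cJ_\Gamma$ be the ideal generated by the
finite sets and the sets $N_\alpha$ with $\alpha\in\Gamma$. Then
\[
\pi(\cJ_\Gamma)\pi(N_\alpha)y=\lim_{A\in\cJ_\Gamma}\pi(A\cap N_\alpha)y=
\begin{cases}
\pi(N_\alpha)y,&\alpha\in\Gamma,\\
\sum_{n\in N_\alpha}\pi(\{n\})y,&\alpha\notin\Gamma.
\end{cases}
\]
If the conclusion failed for every $\alpha$, the operator
$\pi(\cJ_\Gamma)$ would determine $\Gamma$, and $L(Y)$ would have at least
$2^\cc$ elements.
\end{proof}

\begin{defn}[\cite{JPS}, \cite{Kon}]
An unconditional FDD of $X$, with basis projections $P_A$, has property
{\rm(\#)} if there is an almost disjoint continuum $(N_\alpha)$ such that
$X$ is isomorphic to each $P_{N_\alpha}X$. It has property {\rm(\#$'$)} if
there is one such that $X$ is isomorphic to a complemented subspace of
each $P_{N_\alpha}X$.
\end{defn}

\begin{theorem}\label{thm:main}
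Every Banach space that has an unconditional FDD with property
{\rm(\#)}, or just {\rm(\#$'$)}, has the SHAI property.
\end{theorem}

\begin{proof}
If $\Phi$ is not injective, then $\Phi(P_n)=0$ for all $n$. By
Proposition \ref{prop:count}, $\Phi(P_{N_\alpha})=0$ for some $\alpha$.
The identity of $X$ factors through $P_{N_\alpha}$, so $\Phi(I)=0$, a
contradiction.
\end{proof}

In particular, finite cotype can be dropped from
\cite[Corollary 1.5]{JPS}.

\begin{corollary}
Every space with a subsymmetric basis has the SHAI property.
\end{corollary}

For spaces without an unconditional FDD we use
Proposition \ref{prop:count} as a continuity principle. Call a system of
projections \emph{spreading} if for every infinite set
$A=\{a_1<a_2<\cdots\}$ there are $U,V\in L(X)$ with $VP_AU=P_\N$ and
$VP_{a_n}U=P_n$ for all $n$.

\begin{lemma}\label{lem:spread}
If $(P_A)$ is spreading, then $\Phi(P_\N)y=\sum_n\Phi(P_n)y$ for all
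$y\in Y$.
\end{lemma}

\begin{proof}
Take $A=N_\alpha$ from Proposition \ref{prop:count}, and multiply the
identity given there by $\Phi(V)$ on the left and $\Phi(U)$ on the right.
\end{proof}

\begin{corollary}\label{cor:compact}
The space $C_\infty$ has the SHAI property.
\end{corollary}

\begin{proof}
Let $p_A$ be the coordinate projections on $\ell^2$, and put $P_Ax=p_Ax$
and $Q_Ax=xp_A$ for $x\in C_\infty$. Both systems are spreading. Indeed,
if $u$ is the isometry sending the $n$th unit vector to the $a_n$th, take
$Ux=ux$, $Vx=u^*x$ for the first and $Ux=xu^*$, $Vx=xu$ for the second.
Hence $y=\sum_m\sum_n\Phi(P_mQ_n)y$ for all $y\in Y$. Each $P_mQ_n$ has
rank one, so $\Phi$ must be injective.
\end{proof}

\begin{theorem}\label{thm:L1}
The space $L^1$ has the SHAI property.
\end{theorem}

\begin{proof}
We work on $\Delta=\{-1,1\}^\N$ with its Haar measure $\lambda$. For a
Borel set $B$, let $M_B$ be multiplication by $\one_B$, and put
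$\mu(B)=\Phi(M_B)$. The first three steps show that $Y$ is separable.

\emph{Step 1: $\mu(\cdot)y$ is a measure of finite variation.}
If $B_1,B_2,\dots$ are disjoint sets of positive measure, the spaces
$L^1(B_n)$ are mutually isometric and form an $\ell^1$ sum. So
$P_A=M_{\bigcup_{n\in A}B_n}$ defines a spreading system. By
Lemma \ref{lem:spread}, $B\mapsto\mu(B)y$ is countably additive for each
$y$, and it clearly vanishes on null sets. Moreover, for disjoint
$B_1,\dots,B_m$,
\begin{equation}\label{eq:var}
\sum_j\|\mu(B_j)y\|\le\kappa\|\Phi\|\,\|y\|.
\end{equation}
This follows from the lifting argument of \cite{JPS}. Fix a unit vector
$y_0$, choose contractions $S_j$ on $Y$ with
$S_j\mu(B_j)y=\|\mu(B_j)y\|y_0$, and lift them to $T_j$ with
$\|T_j\|\le\kappa$. Then $\|\sum_jT_jM_{B_j}\|\le\kappa$. Applying $\Phi$
and evaluating at $y$ gives \eqref{eq:var}.

\emph{Step 2: an idempotent that commutes with $\mu$.}
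Take $y\neq0$ and let $g\in L^1$ be the density of the variation of
$\mu(\cdot)y$. After replacing $y$ by $\mu(\{g\le k\})y$ for a large $k$,
we have $y\ne0$ and $\|\mu(B)y\|\le k\lambda(B)$ for all $B$. So there is a
bounded operator $J\colon L^1\to Y$ with $J\one_B=\mu(B)y$. Choose
$y^*\in Y^*$ with $y^*(y)\ne0$, and for $z\in Y$ let $Rz\in L^1$ be the
density of $B\mapsto y^*(\mu(B)z)$. The operator $R$ is bounded by
\eqref{eq:var}, and
\[
JM_B=\mu(B)J,\qquad R\mu(B)=M_BR .
\]
It follows that $RJ$ is multiplication by the bounded function $h=Ry$.
Since $\int h\,d\lambda=y^*(y)\ne0$, there is a set $B_0$ of positive
measure on which $|h|$ is bounded away from zero. Let $D$ be
multiplication by $\one_{B_0}/h$ and put $Q=JDR$. Then $Q$ is an
idempotent with separable range that commutes with every $\mu(B)$. If
$B\subset B_0$ has positive measure, then $RQ\mu(B)y=\one_Bh$, so
$Q\mu(B)\ne0$.

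\emph{Step 3: localization.}
Write $Q=\Phi(S)$ and put $\eps=1/(3\|\Phi\|)$. We use the standard
representation of an operator on $L^1$ by measures (see \cite{Kal}): there
is a bounded, weak$^*$ measurable family $(\nu_t)_{t\in\Delta}$ of measures
on $\Delta$ such that $(S^*\varphi)(t)=\int\varphi\,d\nu_t$ a.e.\ for each
$\varphi\in C(\Delta)$. Let $\Delta_n(t)$ be the cylinder of points that
agree with $t$ in the first $n$ coordinates. The functions
\[
\zeta(t)=\nu_t(\{t\})=\lim_n\nu_t(\Delta_n(t)),\qquad
\rho_n(t)=|\nu_t|(\Delta_n(t))-|\zeta(t)|
\]
are measurable, and $\rho_n\to0$ pointwise. Hence there are $n$, a
cylinder $\Delta'$ of level $n$, a scalar $\zeta_0$, and a set
$B\subset B_0\cap\Delta'$ of positive measure such that
\[
|\nu_t-\zeta_0\delta_t|(\Delta')=\rho_n(t)+|\zeta(t)-\zeta_0|\le\eps
\qquad(t\in B).
\]
Testing against continuous functions supported in $\Delta'$ gives
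$\|M_{\Delta'}(S-\zeta_0I)M_B\|\le\eps$. Thus
$\|M_B(S-\zeta_0I)M_B\|\le\eps$, and so
$\|(Q-\zeta_0I)\mu(B)\|\le1/3$. The restriction of $Q$ to $\mu(B)Y$ is a
non zero idempotent, and by the last estimate it cannot have both $0$ and
$1$ as eigenvalues. It is therefore the identity, so $\mu(B)Y$ is
separable. The identity of $L^1$ factors through $M_B$, so $Y$ is a
continuous image of $\mu(B)Y$ and is separable too.

\emph{Step 4: conclusion.}
Suppose that $\Phi$ is not injective. Let $(N_\alpha)$ be an almost
disjoint continuum, and let $\Ex_\alpha$ be the conditional expectation
with respect to the coordinates in $N_\alpha$. Its range is isometric to
$L^1$, so $\Phi(\Ex_\alpha)$ is a non zero idempotent. Pick a unit vector
$y_\alpha$ in its range. For $\alpha\ne\beta$ the operator
$\Ex_\alpha\Ex_\beta$ has finite rank, so
$\Phi(\Ex_\alpha)(y_\alpha-y_\beta)=y_\alpha$ and
$\|y_\alpha-y_\beta\|\ge1/\|\Phi\|$. This contradicts the separability
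of $Y$.
\end{proof}

Together with \cite{Horv} and \cite{JPS}, this gives the SHAI property for
$L^p$ in the whole range $1\le p\le\infty$.

\begin{theorem}\label{thm:CK}
If $K$ is a compact metric space, then $C(K)$ has the SHAI property.
\end{theorem}

\begin{proof}
By the theorems of Miljutin \cite[Section 4.4]{AK} and
Mazurkiewicz--Sierpi\'nski \cite{MS}, we may assume that $K$ is the Cantor
set or a countable compact interval of ordinals. Suppose that $\Phi$ is
not injective, and fix $y\in Y$ and $\eps>0$. For clopen $B$, define $M_B$
and $\mu(B)$ as before. We claim that every $t\in K$ has a clopen
neighborhood $W$ with $\|\mu(W)y\|<\eps$.

If $t$ is isolated, take $W=\{t\}$. Otherwise $t$ has a decreasing base
$(W_n)$ of clopen neighborhoods such that $K_n=W_n\setminus W_{n+1}$ is
homeomorphic to a clopen subset of $K_m$ whenever $n\le m$. In the Cantor
set any strictly decreasing clopen base will do. For a limit ordinal
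$t=\gamma+\omega^\beta$, choose $\beta_1\le\beta_2\le\cdots<\beta$ with
$\sum_n\omega^{\beta_n}=\omega^\beta$, and let
$W_n=(\gamma+\omega^{\beta_1}+\dots+\omega^{\beta_{n-1}},\,t]$. Put
\[
P_Af=(f-f(t))\one_{\bigcup_{n\in A}K_n}.
\]
This is a system of projections on $C(K)$, and it is spreading. Indeed,
given $A=\{a_1<a_2<\cdots\}$, take homeomorphisms $\phi_n$ from $K_n$ onto
clopen subsets of $K_{a_n}$. Let $Uf=(f-f(t))\circ\phi_n^{-1}$ on each
$\phi_n(K_n)$ and $Vf=(f-f(t))\circ\phi_n$ on each $K_n$, both functions
being zero elsewhere. Since $M_{W_n}-P_{\{n,n+1,\dots\}}$ has rank one,
Lemma \ref{lem:spread} gives $\mu(W_n)y\to0$. This proves the claim.

By compactness, $K$ has a clopen partition $B_1,\dots,B_m$ with
$\|\mu(B_j)y\|\le\|\Phi\|\eps$ for all $j$. Fix a unit vector $y_0$ and
choose $T_j\in L(C(K))$ with $\Phi(T_j)y_0=\mu(B_j)y$ and
$\|T_j\|\le\kappa\|\Phi\|\eps$. The operator $T=\sum_jM_{B_j}T_j$ has norm
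at most $\max_j\|T_j\|$, and $\Phi(T)y_0=y$. So
$\|y\|\le\kappa\|\Phi\|^2\eps$. As $y$ and $\eps$ were arbitrary,
$Y=\{0\}$, a contradiction.
\end{proof}

\section{Examples among the complemented subspaces of $L^p$}

We now show that the remaining hypothesis of Theorem \ref{thm:main},
property (\#$'$), cannot be omitted, even for complemented subspaces of
$L^p$. A \emph{character} is a non zero multiplicative linear functional.
If $X$ is infinite dimensional and $L(X)$ has a character, then $X$ fails
the SHAI property \cite[Lemma 2.2]{Horv}.

\begin{theorem}\label{thm:example}
Let $1<p<\infty$, $p\ne2$. There is an infinite dimensional complemented
subspace $X$ of $L^p$, with an unconditional basis, such that:
\begin{enumerate}
\item[\rm(i)] $L(X)$ has a character. Consequently $X$ fails the SHAI
property, and the powers $X,X^2,X^3,\dots$ are mutually non isomorphic.
\item[\rm(ii)] There are continuum many subsequences of the basis such
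that the closed span of none of them is isomorphic to a complemented
subspace of the closed span of another.
\item[\rm(iii)] There is a continuous, non injective homomorphism from
$L(\ell^p(X))$ onto $L(\ell^p)$.
\end{enumerate}
\end{theorem}

The construction in \cite{BRS} gives $\aleph_1$ isomorphism types of
complemented subspaces of $L^p$. As far as we know, a continuum of them was
not previously available without the continuum hypothesis.

For $p>2$ our space is spanned by part of the natural basis of the third
tensor power, in the sense of Schechtman \cite{Sch}, of Rosenthal's space
$X_p$ \cite{Ros}. Its norm is given by partitions and weights, as in the
work of Alspach and Tong \cite{AT}. The basis is indexed by the edges of a
sequence of random graphs, and we show that taking the diagonal of an
operator is multiplicative at most edges. Characters that come from random
finite dimensional blocks, or from the diagonal with respect to an
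unconditional basis, occur for quite different spaces in the work of
Mankiewicz \cite{Man} and of Gowers and Maurey \cite{GM}.

We begin with the graphs. An edge is a two element set of vertices, so a
map $\sigma$ on vertices sends $e=\{a,b\}$ to
$\sigma(e)=\{\sigma(a),\sigma(b)\}$.

\begin{lemma}\label{lem:graph}
For every large $N$ there is a graph on $N$ vertices with the following
properties, where $d=N^{1/5}$.
\begin{enumerate}
\item[\rm(G1)] All degrees lie between $d/2$ and $2d$.
\item[\rm(G2)] Any $u$ vertices span at most $u(4ud/N+2\log N)$ edges. If
$u\le\sqrt N$, they span at most $4u$ edges.
\item[\rm(G3)] If a self-map of the vertex set sends a set $W$ of edges
injectively onto a set of edges disjoint from $W$, then $|W|<2N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Include each edge independently with probability $\rho=d/N=N^{-4/5}$. We
check that each property fails with probability $o(1)$. For (G1) this is
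Chernoff's inequality. The probability that $u$ given vertices span at
least $m$ edges is at most $(3u^2\rho/(2m))^m$. If
$m\ge u(4u\rho+2\log N)$, this is at most $(3/8)^m\le N^{-6u/5}$. If
$u\le\sqrt N$ and $m=4u$, it is at most $(u\rho)^{4u}\le N^{-6u/5}$. There
are at most $N^u$ sets of size $u$, and $\sum_{u\ge1}N^{-u/5}\to0$, which
handles (G2). Finally, there are at most $N^N(3N/4)^{2N}\le N^{3N}$ ways to
choose a self-map and a set of $2N$ pairs of vertices. Such a choice
violates (G3) only if $4N$ specified distinct pairs are all edges, and this
has probability $N^{-16N/5}$.
\end{proof}

Fix vertex disjoint graphs $(V_n,E_n)$ as in Lemma \ref{lem:graph}, with
parameters $N_n$ and $d_n$, such that $N_{n+1}\ge\sum_{m\le n}N_m^2$. Put
$V=\bigcup_nV_n$ and $E=\bigcup_nE_n$. Note that $|E_n|\ge d_nN_n/4$.

\begin{lemma}\label{lem:rigid}
For each $a\in V_n$ let $\Lambda(a)$ be a subset of $V$ with at most $k$
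elements. Let $W\subset E_n$ and let $\phi\colon W\to E$ be at most $h$ to
one. Suppose that for each $e=\{a,b\}\in W$ the edge $\phi(e)$ differs from
$e$ and joins a point of $\Lambda(a)$ to a point of $\Lambda(b)$. Then
$|W|\le11hk^2N_n$.
\end{lemma}

\begin{proof}
Choose $\sigma(a)\in\Lambda(a)$ uniformly and independently, with
$\sigma(a)=a$ if $\Lambda(a)$ is empty. For $e\in W$ we have
$\sigma(e)=\phi(e)$ with probability at least $k^{-2}$. So there are
$\sigma\colon V_n\to V$ and $W'\subset W$, with $|W'|\ge|W|/(hk^2)$, such
that on $W'$ the map $\sigma$ is injective and agrees with $\phi$.

At most $N_n$ edges of $W'$ are sent into $\bigcup_{m<n}E_m$, because that
set has at most $N_n$ elements. At most $4N_n$ are sent into
$\bigcup_{m>n}E_m$, by (G2) applied to the sets $\sigma(V_n)\cap V_m$. Let
$W''$ be the rest of $W'$. Joining $e$ to $\sigma(e)$ whenever both lie in
$W''$ gives a loopless graph on $W''$ with degrees at most two. Hence some
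subset of $W''$ with at least $|W''|/3$ elements is disjoint from its
image. We may redefine $\sigma$ at the vertices that it sends outside
$V_n$, so (G3) gives $|W''|<6N_n$. Thus $|W'|\le11N_n$.
\end{proof}

Until further notice $2<p<\infty$ and $r=p/2$. Split $\N$ into infinite
sets $\N_1,\N_2,\dots$ and put
\[
H_i=\bigcup_{n\in\N_i}E_n,\qquad v_i=\frac1{\log(i+2)} .
\]
For a scalar family $x=(x_f)_{f\in E}$ let
\[
|x|_i=v_i^2\Big(\sum_{f\in H_i}|x_f|^2\Big)^{1/2}\quad(i\ge1),\qquad
|x|_0=\Big(\sum_{i\ge1}v_i^2|x|_i^2\Big)^{1/2}.
\]
On the disjoint union $\Omega=E\sqcup V\sqcup\{0,1,2,\dots\}$ define a non
negative function $q(x)$ by
\begin{align*}
q(x)(f)&=|x_f|^2&&(f\in E),\\
q(x)(a)&=v_i^2\sum_{f\ni a}|x_f|^2&&(a\in V_n,\ n\in\N_i),\\
q(x)(i)&=|x|_i^2&&(i\ge0).
\end{align*}
Let $X$ be the space of those $x$ for which
\[
\|x\|=\|q(x)\|_r^{1/2}
\]
is finite, where $\|\cdot\|_r$ is the norm of $\ell^r(\Omega)$. We identify
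an edge with its unit vector. These vectors form a $1$-unconditional basis
of $X$. For $T\in L(X)$ we write $T_{fe}=(Te)_f$, and $R_J$ denotes the
basis projection onto the span of $\bigcup_{j>J}H_j$. The symbols
$\theta_k$ and $\theta_e$ stand for independent random signs.

We record four estimates. First,
\begin{equation}\label{eq:l2}
\|x\|^2\le\|q(x)\|_1\le5\|x\|_2^2 .
\end{equation}
Second, each coordinate of $q$ is the square of a Hilbertian seminorm, so
$\Ex\,q(\sum\theta_kz_k)=\sum q(z_k)$. The triangle inequality in $\ell^r$
and the Khintchine--Kahane inequality in each coordinate give a constant
$K_p$ such that
\begin{equation}\label{eq:kh}
\Big\|\sum_kq(z_k)\Big\|_r\le\Ex\Big\|\sum_k\theta_kz_k\Big\|^2
\le K_p^2\Big\|\sum_kq(z_k)\Big\|_r .
\end{equation}
Third, let $W\subset H_i$ be finite and non empty, with each vertex on at
most $D$ edges of $W$. The restrictions of $q(\one_W)$ to $E$, $V$ and
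$\{0,1,\dots\}$ have $\ell^r$ norms at most $|W|^{1/r}$,
$(2D^{r-1}|W|)^{1/r}$ and $2v_i^4|W|$. Hence
\begin{equation}\label{eq:flat}
\frac{\|\one_W\|^2}{|W|}\le2v_i^4+3\Big(\frac D{|W|}\Big)^{1-1/r}.
\end{equation}
Fourth, if no $H_i$ meets the supports of two of the vectors $z_k$, then
\begin{equation}\label{eq:sum}
\Big\|\sum_kz_k\Big\|^p\le\sum_k\|z_k\|^p+\Big(\sum_k|z_k|_0^2\Big)^{p/2}.
\end{equation}

\begin{proposition}\label{prop:compl}
The space $X$ is isomorphic to a complemented subspace of $L^p$.
\end{proposition}

\begin{proof}
We use two theorems of Rosenthal \cite{Ros}. For independent mean zero
random variables $F_k$,
\begin{equation}\label{eq:ros}
\Big\|\sum F_k\Big\|_p^p\approx\sum\|F_k\|_p^p+
\Big(\sum\|F_k\|_2^2\Big)^{p/2},
\end{equation}
with constants depending only on $p$. If the variables are symmetric and
three valued, the orthogonal projection onto their closed span is bounded
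on $L^p$.

Take independent symmetric three valued variables $\xi_s$, for
$s\in V\sqcup\N$, with $\|\xi_s\|_p=1$, and with $\|\xi_s\|_2=v_i$ when
$s=i$ or $s$ is a vertex of $H_i$. Let $Q$ be the orthogonal projection
onto their span. As in \cite{Sch}, $Q\otimes Q\otimes Q$ is a bounded
projection from $L^p((0,1)^3)$ onto the closed span of the functions
$\xi_s\otimes\xi_t\otimes\xi_u$, and these form an unconditional basic
sequence by the iterated Khintchine inequality. So every subfamily has
complemented closed span. Order $V$, and for $e=\{a,b\}\in H_i$ with $a<b$
put $g_e=\xi_i\otimes\xi_a\otimes\xi_b$. It remains to show that
$\|\sum x_eg_e\|_p\approx\|x\|$ for finitely supported $x$.

If $h_a$ are vectors in a Hilbert space, indexed by vertices of $H_i$, then
\[
\Ex\Big\|\sum_a\xi_ah_a\Big\|^p\approx
\sum_a\|h_a\|^p+v_i^p\Big(\sum_a\|h_a\|^2\Big)^{p/2}.
\]
(Realize the Hilbert space as a space of Gaussian variables and integrate
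\eqref{eq:ros}.) Let $F_i=\sum_{e\in H_i}x_eg_e$. Applying this formula in
the second variable and then in the third, we get
\begin{align*}
\|F_i\|_p^p\approx\sum_e|x_e|^p
&+v_i^p\sum_a\Big(\sum_{b>a}|x_{\{a,b\}}|^2\Big)^{p/2}\\
&+v_i^p\sum_b\Big(\sum_{a<b}|x_{\{a,b\}}|^2\Big)^{p/2}+|x|_i^p,
\end{align*}
where the sums involve only edges of $H_i$. The two middle terms together
are equivalent to the sum of $q(x)(a)^r$ over the vertices of $H_i$. The
$F_i$ are independent with mean zero, and $\|F_i\|_2=v_i|x|_i$. One more
use of \eqref{eq:ros} completes the proof.
\end{proof}

The next proposition is the heart of the construction. It rests on the
following gap. The sum of $m$ edges of $H_i$ through one vertex has norm at
least $v_i\sqrt m$, while for large $m$ the sum of $m$ well spread edges has
norm of order $v_i^2\sqrt m$. So an operator that can be undone must, in a
weak sense, preserve incidence of edges, and Lemma \ref{lem:rigid} then
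keeps it from moving most of them.

\begin{proposition}\label{prop:key}
Let $S,T\in L(X)$ have norm at most one, and suppose that $R_JT=0$ for some
$J$. Then for every $i\ge1$,
\[
\limsup_{n\in\N_i}\frac1{|E_n|}\sum_{e\in E_n}\ \sum_{f\in E\setminus\{e\}}
|S_{ef}T_{fe}|\le5K_pv_i .
\]
\end{proposition}

\begin{proof}
Write $v=v_i$. On the span of $H_1\cup\dots\cup H_J$ the norm of $X$ is
equivalent to the $\ell^2$ norm. So by \eqref{eq:l2} there is $M\ge1$ with
$\|q(Tx)\|_1\le M\|x\|_2^2$ for all $x\in\ell^2(E)$. In particular $T$ has
norm at most $\sqrt M$ on $\ell^2(E)$, and
\begin{equation}\label{eq:M}
\|q(Te)\|_1\le M\quad(e\in E),\qquad
\sum_{e\in E}|T_{fe}|^2\le M\quad(f\in E).
\end{equation}
Choose $\eta>0$ with $\eta^{1-1/r}M^{1/r}\le v^4$ and an integer
$k\ge M/\eta$. Then let $\delta>0$ be arbitrary. These quantities stay
fixed as $n\to\infty$ in $\N_i$, and the constants in $O(\cdot)$ may depend
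on them. We write $N=N_n$ and $d=d_n$, and assume that $2M/d\le\eta$.

\emph{Step 1: lists.} For $a\in V_n$ put
\[
m_a=\frac1{\deg a}\sum_{e\ni a}q(Te),\qquad
\Lambda(a)=\{s\in V: m_a(s)>\eta\}.
\]
By \eqref{eq:M} and (G1) we have $\|m_a\|_1\le M$, $|\Lambda(a)|\le k$, and
$m_a(f)\le2M/d\le\eta$ for all $f\in E$. Also $m_a(j)=0$ for $j>J$. For
$s\in V$ let $U_s=\{a\in V_n:s\in\Lambda(a)\}$, so that
$\sum_s|U_s|\le kN$. Put
\[
V^*=\{s\in V:|U_s|>\delta N\},\qquad\Omega^*=V^*\cup\{0,1,\dots,J\}.
\]
Then $|\Omega^*|\le k/\delta+J+1$, a bound that does not depend on $n$.

\emph{Step 2: bad edges.} Call $e=\{a,b\}\in E_n$ \emph{bad} if one of the
following holds, and \emph{good} otherwise.
\begin{enumerate}
\item[(B1)] $\|q(Te)|_{\Omega^*}\|_r>4v^4$.
\item[(B2)] $\Lambda(a)\cap\Lambda(b)\not\subset V^*$.
\item[(B3)] Some edge $f\ne e$ with $|T_{fe}|>\delta$ joins a point of
$\Lambda(a)$ to a point of $\Lambda(b)$.
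\end{enumerate}
To count the edges of type (B1), split the ball of radius $M$ in
$\ell^r(\Omega^*)$ into $O(1)$ cells of diameter at most $v^4$. Let $W$ be
the set of edges of type (B1) for which $q(Te)|_{\Omega^*}$ lies in a given
cell. If $W\ne\emptyset$, the average of these restrictions has norm
greater than $3v^4$. By \eqref{eq:kh}, unconditionality and
\eqref{eq:flat},
\[
3v^4<\frac1{|W|}\Big\|\sum_{e\in W}q(Te)\Big\|_r
\le\frac{\|\one_W\|^2}{|W|}\le2v^4+3\Big(\frac{2d}{|W|}\Big)^{1-1/r}.
\]
So $|W|=O(d)$, and there are $O(d)$ edges of type (B1) in all.

An edge of type (B2) has both ends in $U_s$ for some $s\notin V^*$. By
(G2), the number of such edges is at most
\[
\sum_{s\notin V^*}|U_s|(4\delta d+2\log N)\le kN(4\delta d+2\log N).
\]
For each $e$ of type (B3) choose a witness $f=\phi(e)$. By \eqref{eq:M},
$\phi$ is at most $M/\delta^2$ to one, so there are $O(N)$ such edges by
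Lemma \ref{lem:rigid}. Since $|E_n|\ge dN/4$, the proportion of bad edges
in $E_n$ is at most $16k\delta+o(1)$.

\emph{Step 3: the estimate at a vertex.} For $a\in V_n$ let
\[
D_a=\{f\in E: f\cap\Lambda(a)\subset V^*\}.
\]
For a good edge $e\ni a$ put $c(a,e)=\sum_{f\in D_a}|S_{ef}T_{fe}|$. Let
$z_{a,e}$ be the restriction of $Te$ to $D_a$, with its coordinates
multiplied by scalars of modulus one so that $(Sz_{a,e})_e=c(a,e)$. For a
bad edge $e\ni a$ put $c(a,e)=0$ and $z_{a,e}=0$. Consider
\[
u_a=\frac1{\deg a}\sum_{e\ni a}q(z_{a,e}),
\]
which satisfies $0\le u_a\le m_a$. Good edges fail (B1), so the restriction
of $u_a$ to $\Omega^*$ has $\ell^r$ norm at most $4v^4$. By the definition
of $D_a$, the function $u_a$ vanishes on $\Lambda(a)\setminus V^*$. Hence
$u_a\le\eta$ off $\Omega^*$, and the $\ell^r$ norm of this part is at most
$\eta^{1-1/r}M^{1/r}\le v^4$. Thus $\|u_a\|_r\le5v^4$.

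Let $z=\sum_{e\ni a}\theta_ez_{a,e}$. Since
$v^2\sum_{e\ni a}|(Sz)_e|^2=q(Sz)(a)\le\|z\|^2$, the Cauchy--Schwarz
inequality and \eqref{eq:kh} give
\begin{equation}\label{eq:star}
\sum_{e\ni a}c(a,e)=\Ex\sum_{e\ni a}\theta_e(Sz)_e
\le\frac{\sqrt{\deg a}}{v}\,\Ex\|z\|\le\sqrt5\,K_p\,v\deg a .
\end{equation}

\emph{Step 4: summation.} Let $e=\{a,b\}$ be good, and let $f\ne e$ be an
edge outside $D_a\cup D_b$. Then $f$ contains some
$s\in\Lambda(a)\setminus V^*$ and some $t\in\Lambda(b)\setminus V^*$. As
(B2) fails, $s\ne t$, so $f=\{s,t\}$. There are at most $k^2$ such edges.
Each has $|T_{fe}|\le\delta$ because (B3) fails, and
$|S_{ef}|\le\|f\|\le3$. Therefore
\[
\sum_{f\ne e}|S_{ef}T_{fe}|\le c(a,e)+c(b,e)+3k^2\delta .
\]
For a bad edge we use the bound $\sum_f|S_{ef}T_{fe}|\le1$, which follows
from $1$-unconditionality. Now sum \eqref{eq:star} over $a\in V_n$, using
$\sum_a\deg a=2|E_n|$. The upper limit in the statement is then at most
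$2\sqrt5K_pv+3k^2\delta+16k\delta$. Since $k$ does not depend on $\delta$,
we may let $\delta\to0$.
\end{proof}

A standard blocking argument removes the restriction on the range of $T$.

\begin{lemma}\label{lem:tail}
Let $A$ be an operator of norm at most one from $X$ into a Hilbert space,
and let $\eps>0$. Then there is $J$ such that
$\|Ax\|\le|x|_0+\eps\|x\|$ for all $x\in R_JX$.
\end{lemma}

\begin{proof}
Otherwise there are finitely supported unit vectors $z_k$ with
$\|Az_k\|>|z_k|_0+\eps$, such that no $H_i$ meets two of their supports. We
may assume that $|z_k|_0\to\tau$. Averaging over signs and using
\eqref{eq:sum},
\[
\Big(\sum_{k\le m}\|Az_k\|^2\Big)^{1/2}\le m^{1/p}+
\Big(\sum_{k\le m}|z_k|_0^2\Big)^{1/2}.
\]
Dividing by $\sqrt m$ and letting $m\to\infty$ gives $\tau+\eps\le\tau$.
\end{proof}

\begin{proposition}\label{prop:diag}
For all $S,T\in L(X)$,
\[
\lim_{i\to\infty}\ \limsup_{n\in\N_i}\frac1{|E_n|}\sum_{e\in E_n}
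|(ST)_{ee}-S_{ee}T_{ee}|=0 .
\]
\end{proposition}

\begin{proof}
Assume that $\|S\|,\|T\|\le1$ and let $\eps>0$. If $x$ is supported in
$H_i$, then $|x|_0\le v_i\|x\|$. Apply Lemma \ref{lem:tail} to the
Hilbertian seminorm $x\mapsto|Tx|_0$. We find that for all large $i$ we
have $v_i\le\eps$, and $|Tx|_0\le2\eps\|x\|$ for all $x$ supported in
$H_i$. Fix such an $i$. The same lemma gives $J\ge i$ such that
$|Sz|_i\le|z|_0+\eps\|z\|$ for $z\in R_JX$. So $U=SR_JT$ satisfies
$|Ux|_i\le3\eps\|x\|$ for $x$ supported in $H_i$. For $n\in\N_i$ it follows
that
\[
v_i^4\sum_{e\in E_n}|U_{ee}|^2\le\sum_{e\in E_n}|Ue|_i^2
=\Ex\Big|U\sum_{e\in E_n}\theta_ee\Big|_i^2\le9\eps^2\|\one_{E_n}\|^2 .
\]
By \eqref{eq:flat}, the average of $|U_{ee}|$ over $E_n$ is at most $5\eps$
for all large $n\in\N_i$. The operator $T'=(I-R_J)T$ has norm at most one,
and for $e\in H_i$,
\[
(ST)_{ee}-S_{ee}T_{ee}=U_{ee}+\sum_{f\ne e}S_{ef}T'_{fe}.
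\]
By Proposition \ref{prop:key}, the upper limit over $n\in\N_i$ in the
statement is at most $5(1+K_p)\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
First let $p>2$. By Proposition \ref{prop:compl} it is enough to verify
(i)--(iii) for the space $X$ defined above. Call $W\subset E$
\emph{negligible} if
\[
\lim_{i\to\infty}\ \limsup_{n\in\N_i}\frac{|W\cap E_n|}{|E_n|}=0 .
\]
The negligible sets form an ideal. So each set that is not negligible
belongs to an ultrafilter $\cU$ on $E$ that contains no negligible set. For
such an ultrafilter put
\[
\chi_\cU(T)=\lim_{e\to\cU}T_{ee}\qquad(T\in L(X)).
\]
By Proposition \ref{prop:diag}, the set
$\{e:|(ST)_{ee}-S_{ee}T_{ee}|>\eps\}$ is negligible for all $S$, $T$ and
$\eps>0$. Hence $\chi_\cU$ is a character. Its kernel is a non zero ideal,
so it contains the finite rank operators.

(i) We have found a character. Applying it entry by entry to an isomorphism
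from $X^m$ onto $X^n$ and to its inverse gives an invertible $n\times m$
scalar matrix, so $m=n$.

(ii) For $A\subset\N$ let $P_A$ be the basis projection onto the span $X_A$
of $\bigcup_{i\in A}H_i$. If $A\setminus B$ is infinite, then
$\bigcup_{i\in A\setminus B}H_i$ is not negligible, so we can choose $\cU$
with $\chi_\cU(P_A)=1$ and $\chi_\cU(P_B)=0$. Then $P_A$ does not factor
through $P_B$, so $X_A$ is not isomorphic to a complemented subspace of
$X_B$. Now let $A$ run through an almost disjoint continuum.

(iii) Here the ultrafilter must be chosen with more care. Call $W\subset E$
\emph{thin} if
\[
A(W)=\{i:W\cap H_i\text{ is infinite}\}
\]
has asymptotic density zero in $\N$. The thin sets form an ideal, and the
complement of a thin set is not negligible. So there is an ultrafilter
$\cU$ containing no thin set and no negligible set. Let $\chi=\chi_\cU$,
and let $\iota\colon X\to\ell^2(E)$ be the positive diagonal operator with
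$\|\iota x\|_2=|x|_0$. We claim that
\begin{equation}\label{eq:dom}
|\chi(T)|\le4\|\iota T\|\qquad(T\in L(X)).
\end{equation}
The set $W=\{e:|T_{ee}|\ge|\chi(T)|/2\}$ belongs to $\cU$, so $A(W)$ has
positive upper density. For $i\in A(W)$, the set $W\cap H_i$ contains
arbitrarily large finite sets $W_i$ of pairwise disjoint edges. By
\eqref{eq:flat} we can choose $W_i$ so that
$z_i=\one_{W_i}/|\one_{W_i}|_i$ has norm at most $2$. Let $x$ be the sum of
the $z_i$ with $i\in A(W)$ and $i\le k$, and let $m$ be the number of
terms. Then $|x|_0^2\ge v_k^2m$, while $\|x\|^p\le2^pm+|x|_0^p$ by
\eqref{eq:sum}. Along a sequence of $k$ for which $m/k$ stays away from
zero we have $v_k^pm^{p/2-1}\to\infty$. So $0<\|x\|\le2|x|_0$ for a
suitable $k$. Since $x$ is supported in $W$,
\begin{align*}
\|\iota T\|^2\|x\|^2\ge\Ex\Big|T\sum_e\theta_ex_ee\Big|_0^2
&=\sum_e|x_e|^2|Te|_0^2\\
&\ge\sum_e|x_e|^2|T_{ee}|^2|e|_0^2\ge\frac{|\chi(T)|^2}4|x|_0^2 .
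\end{align*}
This proves \eqref{eq:dom}.

Let $Z=\ell^p(X)$. Write $T\in L(Z)$ as a matrix $(T^{kl})$ of operators on
$X$, and put $\Psi(T)=(\chi(T^{kl}))_{k,l}$. For each $e$, the scalar
matrix $(T^{kl}_{ee})_{k,l}$ represents the compression of $T$ to a
$1$-complemented isometric copy of $\ell^p$. Passing to the limit along
$\cU$, we see that $\Psi(T)\in L(\ell^p)$ and $\|\Psi(T)\|\le\|T\|$.

Let $\Pi_m$ be the projection of $Z$ that deletes the first $m$ summands.
For every operator $A\colon Z\to\ell^2(E)$ we have $\|A\Pi_m\|\to0$.
Otherwise there are $\eps>0$ and infinitely many unit vectors, supported on
disjoint sets of summands, whose images have norm at least $\eps$;
averaging over signs then gives $\eps n^{1/2}\le\|A\|n^{1/p}$ for all $n$.
Now let $S,T\in L(Z)$ and let $S^k\colon Z\to X$ be the $k$th row of $S$.
By \eqref{eq:dom},
\[
\Big|\chi((ST)^{kl})-\sum_{j\le m}\chi(S^{kj})\chi(T^{jl})\Big|
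=|\chi((S\Pi_mT)^{kl})|\le4\|\iota S^k\Pi_m\|\,\|T\|,
\]
which tends to zero as $m\to\infty$. So $\Psi$ is a homomorphism.

Since $X$ embeds into $L^p$, Fubini's theorem shows that for each
$(a_{kl})\in L(\ell^p)$ the matrix $(a_{kl}I_X)$ defines a bounded operator
on $Z$. Its image under $\Psi$ is $(a_{kl})$, so $\Psi$ is surjective. It
vanishes on the finite rank operators, so it is not injective.

Finally, if $1<p<2$, take the dual of the space constructed for the
conjugate exponent. All the spaces involved are reflexive, so (ii) passes
to the dual, and the maps $T\mapsto\chi(T^*)$ and $T\mapsto\Psi(T^*)^*$
give (i) and (iii).
\end{proof}

The space $\ell^p(X)$ is again isomorphic to a complemented subspace of
$L^p$ and has an unconditional basis. It is isomorphic to its square, and
it fails the SHAI property by (iii). By Theorem \ref{thm:main}, no
unconditional FDD of $X$ or of $\ell^p(X)$ has property (\#$'$).

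We can now answer \cite[Problem 1.8]{JPS}. Recall that a non zero
idempotent $u$ is \emph{minimal} if no idempotent $w$ other than $0$ and
$u$ satisfies $uw=wu=w$.

\begin{corollary}
For $1<p<\infty$, $p\ne2$, there is a non zero proper closed ideal $\cI$ in
$L(L^p)$ such that $L(L^p)/\cI$ has a minimal idempotent.
\end{corollary}

\begin{proof}
Take $X$ from Theorem \ref{thm:example} and a character $\chi$ on $L(X)$.
Choose $A_0\colon X\to L^p$ and $B_0\colon L^p\to X$ with $B_0A_0=I_X$, and
put $P=A_0B_0$. Let $\cI$ consist of those $T\in L(L^p)$ such that
$\chi(BTA)=0$ for all operators $A\colon X\to L^p$ and
$B\colon L^p\to X$. This is a closed ideal that contains the finite rank
operators but not $P$. For all $T$, $A$ and $B$,
\[
\chi(BPTPA)=\chi(BA_0)\chi(B_0TA_0)\chi(B_0A)=\chi(B_0TA_0)\chi(BPA).
\]
Thus $PTP-\chi(B_0TA_0)P\in\cI$. If $u$ is the class of $P$, then
$u(L(L^p)/\cI)u$ is one dimensional, so $u$ is minimal.
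\end{proof}

The construction depends on Rosenthal's projection, which is not available
at the endpoints. We therefore leave the following open.

\begin{problem}
Does every complemented subspace of $L^1$, or of $C[0,1]$, have the SHAI
property?
\end{problem}

\end{document}
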